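\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem*{thrm*}{Theorem}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmrk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Surf}{\mathrm{Surf}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ku}{\mathit{ku}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\Tot}{Tot}
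\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator*{\colim}{colim}

\title{On Hilbert Schemes of Points and Derived Exponential Functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F=\bigoplus F^n$ be the exponential functor whose value at $\Z$ is the Hopf algebra of symmetric functions.
For every complex surface $S$ we construct a natural equivalence
$C_*(S^{[n]};\Z)\simeq \LL F^n(C_*(S;\Z)[-2])[2n]$, where $S^{[n]}$ is the Hilbert scheme of $n$ points.
In particular the integral homology of $S^{[n]}$ depends only on that of $S$.
We then evaluate the derived functor and obtain a closed formula for $H_*(S^{[n]};\Z)$, including all torsion.
With coefficients in $\Fp$ this gives a version of G\"ottsche's formula that involves the orders of the $p$-torsion in the homology of $S$.
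\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Lambda=\Z[h_1,h_2,\dots]$ be the Hopf algebra of symmetric functions, with $h_i$ of weight $i$.
It is the value at $\Z$ of an \emph{exponential functor} $F$ on free abelian groups, that is, a functor with
$F(L\oplus L')\simeq F(L)\otimes F(L')$ \cite{Touze}.
We write $F^n$ for the part of weight $n$ and $\LL F^n$ for its derived functor.
Grading is homological, and chains have integer coefficients unless stated otherwise.

Derived exponential functors enter topology through Dold's description of symmetric products \cite{Dold}:
$$C_*(\SP^n X)\simeq \LL\Sym^n(C_*(X)).$$
Zakharov \cite{Zak} recently showed that on sufficiently connected complexes a derived exponential functor sees only the algebra underlying its Hopf algebra, and on their duals only the coalgebra.
He deduced that the Dold--Puppe--Thom isomorphism $H_*(K(A,n))\simeq \LL_*\Sym(A[n])$ is functorial for $n\ge 2$.

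If $X$ is a complex curve, $\SP^nX$ is its Hilbert scheme of $n$ points.
For a complex surface $S$, the Hilbert scheme (or Douady space) $S^{[n]}$ is a resolution of $\SP^n S$.
Its rational homology is well understood.
The Betti numbers are given by G\"ottsche's formula \cite{Gottsche}, extended to all complex surfaces in \cite{dCM}, and the sum over $n$ is a Fock space \cite{Nakajima,Grojnowski}.
Much less is known over $\Z$.
Qin--Wang and Li--Qin found bases modulo torsion for projective surfaces with $b_1=0$ \cite{QW,LQ}.
Markman \cite{Markman} for Poisson surfaces, and Totaro \cite{Totaro20} for all projective surfaces, proved that $S^{[n]}$ has no torsion if $S$ has none.
In the presence of torsion, Totaro \cite{Totaro16} studied the mod $2$ cohomology of $S^{[2]}$.
As far as we know, the groups $H_*(S^{[n]};\Z)$ have not been determined for general $n$, even for an Enriques surface, and it was not known whether they depend only on $H_*(S;\Z)$.

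We prove that Dold's theorem has an exact counterpart for Hilbert schemes.

\begin{thrm*}[\ref{thrm:main}]
For every complex surface $S$ and every $n\ge0$ there is an equivalence
$$C_*(S^{[n]})\simeq \LL F^n\big(C_*(S)[-2]\big)[2n],$$
natural with respect to open holomorphic embeddings.
\end{thrm*}

Here $S$ is any complex manifold of dimension two; it need not be compact or algebraic.
The complex $C_*(S)[-2]$ has homology in both positive and negative degrees, and both the product and the coproduct of $\Lambda$ contribute to the answer.

To make the answer explicit, suppose that $H_*(S)$ is finitely generated, with Betti numbers $b_j$.
Only $H_1(S)$ and $H_2(S)$ can have torsion.
Write the torsion subgroup of $H_j(S)$ as $\bigoplus_{q\in T_j}\Z/q$, where $T_j$ is a multiset of prime powers.
Let $G$ be the free abelian group, graded by degree and weight, with G\"ottsche's Poincar\'e series
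$$G(t,z)=\prod_{i\ge1}\frac{(1+t^{-1}z^i)^{b_1}(1+tz^i)^{b_3}}{(1-t^{-2}z^i)^{b_0}(1-z^i)^{b_2}(1-t^2z^i)^{b_4}}.$$
For $q=p^k$ define a complex graded by weight as the derived tensor product
$$E_q=\bigotimes_{i\ge1,\ q\nmid i}\Big(\Z\oplus\bigoplus_{d\ge1}\Z/p^{\,k-v_p(i)+v_p(d)}\Big).$$
All groups on the right are in degree $0$. In the $i$-th factor, $\Z$ has weight $0$ and the $d$-th summand has weight $di$.
Let $E_q^\vee$ be the derived dual of $E_q$, taken in each weight.

\begin{thrm*}[\ref{thrm:formula}]
There is an equivalence of complexes graded by the weight $n$:
$$\bigoplus_{n\ge0}C_*(S^{[n]})[-2n]\simeq G\otimes\bigotimes_{q\in T_1}E_q^\vee\otimes\bigotimes_{q\in T_2}E_q .$$
\end{thrm*}

This determines every group $H_j(S^{[n]};\Z)$.
For example, if the $p$-primary torsion of $H_*(S)$ has exponent $p^k>1$, then that of $H_*(S^{[n]})$ has exponent exactly $p^{k+\lfloor\log_pn\rfloor}$.
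We make no claim about cup products.

The proof compares two opposite filtrations.
The tautological bundles map $\coprod_m S^{[m]}$ to $\Omega^\infty(\ku\wedge S_+)$, in the spirit of Segal's description of connective K-homology \cite{Segal77}.
The chains on the source have an increasing filtration by the number of points.
The chains on the target have a tower of quotients, which we build from the Postnikov tower of $C_*(BU)$ using Bott periodicity, and whose layers are the derived functors of $F$.
We show that the $n$-th stage of the filtration maps by an equivalence to the $n$-th stage of the tower.
The model for this is the pair of opposite filtrations on binomial algebras in \cite[\S5]{Zak}.
Totalizing the Whitehead towers of a cosimplicial object with even homotopy is a familiar device, see \cite{HRW}.
The lattice $F(L)$ is also familiar: it underlies the integral form of a lattice vertex algebra \cite{Borcherds}.

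Section \ref{sect:tower} constructs the tower and Section \ref{sect:main} proves the first theorem.
Section \ref{sect:cyclic} computes $\LL F$ on cyclic groups.
The explicit formula and its consequences are in Section \ref{sect:apps}.

\section{Preliminaries}
We write $\D(\Z)$ for the derived $\infty$-category of abelian groups.
Limits, colimits and tensor products in it are derived.

\subsection{The functor $F$}
For a free abelian group $L$, let $F(L)$ be the commutative ring with generators $h_i(a)$ of weight $i$, for $i\ge1$ and $a\in L$, subject to
$$h(a+b;z)=h(a;z)\,h(b;z),\qquad\text{where } h(a;z)=1+\sum_{i\ge1}h_i(a)z^i .$$
Then $F(\Z)=\Lambda$ and $F(L\oplus L')=F(L)\otimes F(L')$.
Addition $\Z^2\to\Z$ and the diagonal $\Z\to\Z^2$ induce the product and the coproduct of $\Lambda$.
An exponential functor on lattices is determined by its Hopf algebra \cite{Touze}, \cite[\S2.1]{Zak}.
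The functor $F^n$ is polynomial of degree at most $n$.

We use two standard facts.
First, $\Lambda\simeq H_*(BU)$ as Hopf algebras, with weight $n$ corresponding to degree $2n$.
Its graded dual is $\Lambda^\vee=H^*(BU)=\Z[c_1,c_2,\dots]$.
Second, the Hall inner product identifies $\Lambda$ with $\Lambda^\vee$ as Hopf algebras \cite[I.5]{Macdonald}.
Hence $F^n(L^\vee)\simeq F^n(L)^\vee$, naturally in $L$ of finite rank.

\subsection{Derived functors}
Let $P=(P_s^t)_{s,t\ge0}$ be a bicomplex of free abelian groups, whose differentials lower $s$ and raise $t$, and which vanishes for large $t$.
Its \emph{rows} have fixed $t$ and its \emph{columns} have fixed $s$.
The Dold--Kan functor $K$ turns $P$ into a simplicial cosimplicial group.
Following \cite[I.4.2.2]{Illusie}, set
$$\LL F^n(P)=\Tot NF^n(KP),$$
where $N$ is normalization in both directions and bidegree $(s,t)$ contributes to degree $s-t$.
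Since $F^n$ has finite degree, $NF^n(KP)$ is bounded in each direction in which $P$ is bounded \cite{DP}.
Applying a functor preserves simplicial and cosimplicial homotopies.
So a map of bicomplexes that is a homotopy equivalence on every row, or on every column, induces an equivalence on $\LL F^n$.
The Eilenberg--Zilber theorem gives $\LL F(P\oplus P')\simeq \LL F(P)\otimes \LL F(P')$.

\begin{dfn}
Let $C$ be a chain complex of free abelian groups in non-negative degrees.
We define $\LL F^n(C[-2])$ by placing $C$ in the row $t=2$.
\end{dfn}

This depends only on the chain homotopy type of $C$.
More generally $\LL F^n(P)$ depends only on the total complex of $P$ \cite{Illusie}.
We need the following two cases, which can be checked directly.

\begin{lemma}\label{lemma:move}
1. Up to equivalence, $\LL F^n(P)$ does not change when $P$ is translated by $(1,1)$.

2. The complex $\Z\xrightarrow{q}\Z$ gives the same $\LL F^n$ when placed in positions $(1,1)\to(0,1)$ as in positions $(0,0)\to(0,1)$.
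\end{lemma}
\begin{proof}
Let $B$ have $\Z$ in positions $(1,0),(0,0),(1,1)$, with both differentials out of $(1,0)$ equal to the identity.
The inclusion of the entry $(0,0)$ is a homotopy equivalence on columns.
The inclusion of the entry $(1,1)$ is a homotopy equivalence on rows.
Tensoring with $P$ proves 1.

For 2, add to $B$ a copy of $\Z$ in position $(0,1)$, with both differentials into it equal to $q$.
The inclusions of the row $t=1$ and of the column $s=0$ are homotopy equivalences on rows and on columns, respectively.
\end{proof}

Let $S^j_\bullet=\Delta^j/\partial\Delta^j$.
Denote by $\widetilde\Z S^j_\bullet=K(\Z[j])$ its reduced chains, and by $\kappa^\bullet=K(\Z[-2])$ the reduced cochains of $S^2_\bullet$.

\begin{prop}\label{prop:spheres}
1. For $|j|\le2$ the homology of $\LL F(\Z[j])$ is free.
Its Poincar\'e series is $\prod_{i\ge1}(1-t^jz^i)^{-1}$ for even $j$, and $\prod_{i\ge1}(1+t^jz^i)$ for odd $j$.

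2. The cohomology ring of the cosimplicial ring $F(\kappa^\bullet)$ is $\Z[y_1,y_2,\dots]$, where $y_i\in H^2$ has weight $i$.
In weight $i\ge1$ the normalized complex starts in degree $2$ with the group $F^i(\Z)$, and $\langle c_i,y_i\rangle=1$.
\end{prop}
\begin{proof}
The structure maps of $\widetilde\Z S^j_\bullet$ come from maps of based sets.
So, as in \cite{Zak}, the simplicial ring $F(\widetilde\Z S^j_\bullet)$ involves only the augmented algebra $\Lambda=\Sym(Q)$, where $Q=\bigoplus\Z h_i$.
It is $\Sym(Q\otimes\widetilde\Z S^j_\bullet)$.
By the Dold--Thom theorem its homotopy ring is the exterior algebra on $Q$ in degree $1$ if $j=1$, and the divided power algebra on $Q$ in degree $2$ if $j=2$.
The case $j=0$ is clear, and negative $j$ follow by duality.

For 2, the graded dual of $F(\kappa^\bullet)$ is $\Sym(Q'\otimes\widetilde\Z S^2_\bullet)$ with $Q'=\bigoplus\Z c_i$.
Its homotopy ring is the divided power algebra on $Q'$ in degree $2$.
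The product of $F(\kappa^\bullet)$ is dual to a counital coproduct on this ring, which is a ring homomorphism.
The classes of degree $2$ are primitive for degree reasons.
As the ring is torsion-free, this forces the standard coproduct, whose dual algebra is polynomial on the basis $y_i$ dual to $c_i$.
Finally, $S^2_\bullet$ has no simplex other than the base point in degrees $0$ and $1$, and exactly one in degree $2$.
\end{proof}

\subsection{Hilbert schemes}
For a complex surface $S$, the complex manifold $S^{[n]}$ parametrizes the zero-dimensional analytic subspaces $Z\subset S$ of length $n$ \cite{dCM}.
It carries the tautological bundle $\mathcal O^{[n]}$ with fibre $H^0(\mathcal O_Z)$.
For $U\subset S$ open, $U^{[n]}$ is the open set of those $Z$ supported in $U$. Moreover
$$(U\sqcup U')^{[n]}=\coprod_{a+b=n}U^{[a]}\times U'^{[b]}.$$
A \emph{ball} is a surface biholomorphic to the unit ball $B\subset\C^2$.
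The inclusion $B^{[n]}\subset(\C^2)^{[n]}$ is a homotopy equivalence: rescale $Z$ by $1/(1+\max_{z\in Z}|z|)$.

Let $M_n\subset B^{[n]}$ be the punctual Hilbert scheme of subspaces supported at the origin.
It is an irreducible projective variety of dimension $n-1$.
Write $s_k=k!\ch_k$ for the integral Newton classes, so that $s_0$ is the rank.
The only further geometric input is the following known result.

\begin{thrm}\label{thrm:plane}
1. The group $H_*((\C^2)^{[n]})$ is free, and its rank is the number of partitions of $n$.

2. For $n\ge1$ we have $\langle s_{n-1}(\mathcal O^{[n]}),[M_n]\rangle=\pm1$.
\end{thrm}
\begin{proof}
Part 1 follows from the cell decomposition of \cite{ES87} and Poincar\'e duality.

Nakajima's operators identify $\bigoplus_nH^*((\C^2)^{[n]};\mathbb Q)$ with $\mathbb Q[q_1,q_2,\dots]$.
The unit of the $n$-th summand is $q_1^n/n!$, and $q_n$ is the class of the locus of subschemes supported at a single point.
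Lehn \cite[\S4]{Lehn} proved that multiplication by $\ch_\nu(\mathcal O^{[n]})$ is the operator
$$\frac{(-1)^\nu}{(\nu+1)!}\sum_{n_0,\dots,n_\nu>0}q_{n_0+\dots+n_\nu}\,\partial_{n_0}\cdots\partial_{n_\nu},\qquad \partial_m=m\frac{\partial}{\partial q_m}.$$
Applying it to the unit, with $\nu=n-1$, gives $\ch_{n-1}=\pm q_n/n!$.
By \cite{ES98}, $\langle q_n,[M_n]\rangle=\pm n$. This proves 2.
\end{proof}

\section{A tower for connective K-theory}\label{sect:tower}
\subsection{Construction}
Let $\Fin$ be the category of finite sets and $\ku$ the connective complex K-theory spectrum.
For $I\in\Fin$ put
$$T(I)=\Omega^\infty(\ku\wedge I_+),\qquad Y(I)=\Omega^\infty(\Sigma^2\ku\wedge I_+).$$
These are functors from $\Fin$ to $E_\infty$-spaces, and $T(I)=\Omega^2Y(I)$.
By Bott periodicity $Y(I)\simeq BU^I$, with the H-space structure given by Whitney sum.

Consider the cosimplicial $E_\infty$-space
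$$Y^\bullet(I)=\Maps_*(S^2_\bullet,Y(I)),\qquad \Tot Y^\bullet(I)=T(I).$$
Each $Y^k(I)$ is a finite power of $BU$.
The maps induced by morphisms of $\Delta$ and of $\Fin$ are composed of projections, diagonals and sums.
Hence the odd homology vanishes and
\begin{equation}\label{eq:homY}
H_{2m}(Y^\bullet(I))=F^m(\Z^I\otimes\kappa^\bullet),
\end{equation}
naturally in $I$ and compatibly with products. Here $\Z^I$ is the free abelian group on $I$.

\begin{dfn}
Define functors $\Fin\to\D(\Z)$ by
$$W^m(I)=\Tot\,\tau_{\ge2m}C_*(Y^\bullet(I)),\qquad \gr^m=W^m/W^{m+1},\qquad \Phi_n=W^0/W^{n+1},$$
where the quotients are cofibres.
Let $\varepsilon\colon C_*(T(I))\to W^0(I)$ be the canonical map.
\end{dfn}

There are natural fibre sequences $\gr^n\to\Phi_n\to\Phi_{n-1}$, with $\Phi_{-1}=0$.
The totalization of a cosimplicial abelian group in $\D(\Z)$ is its normalized cochain complex.
So \eqref{eq:homY} gives a natural equivalence
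\begin{equation}\label{eq:gr}
\gr^m(I)\simeq NF^m(\Z^I\otimes\kappa^\bullet)[2m]=\LL F^m(\Z^I[-2])[2m].
\end{equation}

The Whitehead tower and $\Tot$ are lax symmetric monoidal.
Therefore $W^\bullet(I)$ is a filtered commutative algebra, and $\varepsilon$ is a map of algebras.
The induced product on $\gr^\bullet(I)$ comes from the cosimplicial ring $F(\Z^I\otimes\kappa^\bullet)$.
By Proposition \ref{prop:spheres} and the K\"unneth theorem,
\begin{equation}\label{eq:grpoly}
\bigoplus_mH_*(\gr^m(I))=\Z[y_{i,a}\mid i\ge1,\ a\in I],\qquad y_{i,a}\in H_{2i-2}(\gr^i(I)).
\end{equation}
These groups lie in even degrees.
Hence $H_*(\Phi_n(I))$ has a finite filtration with quotients $H_*(\gr^m(I))$, $0\le m\le n$.

\subsection{Homology of the tower}
In the next lemma $I$ is a point and we omit it. Thus $T=\Z\times BU$ and $Y=BU$.

\begin{lemma}\label{lemma:symbol}
Let $i\ge1$ and $u\in\widetilde H_{2i-2}(T)$.
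Then $\varepsilon(u)$ has a lift to $H_{2i-2}(W^i)$ whose image in $H_{2i-2}(\gr^i)$ is $\pm\langle s_{i-1},u\rangle\, y_i$.
\end{lemma}
\begin{proof}
The spaces $Y^k$ are simply connected, so $W^1=\Tot\widetilde C_*(Y^\bullet)$.
Thus $u$ defines a class in $H_{2i-2}(W^1)$ lifting $\varepsilon(u)$.
For $1\le m<i$, \eqref{eq:gr} identifies $H_{2i-2}(\gr^m)$ with $H^{2m-2i+2}(F^m(\kappa^\bullet))$.
This group vanishes because $2m-2i+2\le0$.
So the class lifts further, to some $\tilde u\in H_{2i-2}(W^i)$.

We have $Y^0=Y^1=\pt$ and $Y^2=Y$.
Projection to the second partial totalization therefore gives compatible maps
$$W^m\longrightarrow\big(\tau_{\ge2m}C_*(Y)\big)[-2],\qquad m\ge1.$$
On $\gr^i$ it induces the inclusion $H^2(F^i(\kappa^\bullet))\subset F^i(\Z)=H_{2i}(Y)$.
The composite $\widetilde C_*(T)\to W^1\to\widetilde C_*(Y)[-2]$ is induced by the evaluation map $e\colon S^2\wedge\Omega^2Y\to Y$.
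Hence the image of $\tilde u$ in $H_{2i-2}(\gr^i)=\Z y_i\subset H_{2i}(Y)$ is $\pm e_*([S^2]\times u)$.

The map $e$ classifies the product of the Bott class with the universal virtual bundle on $T$.
So $e^*\ch_i=\pm\,\omega\times\ch_{i-1}$, where $\omega$ generates $H^2(S^2)$.
Cup products vanish on a suspension, so Newton's formula gives
$$e^*c_i=\pm(i-1)!\,e^*\ch_i=\pm\,\omega\times s_{i-1}.$$
Since $\langle c_i,y_i\rangle=1$, the lemma follows.
\end{proof}

Let $x_1\in H_0(T)$ be the class of a point of rank one.
For $i\ge2$ let $x_i\in H_{2i-2}(T)$ be any class with $\langle s_{i-1},x_i\rangle=\pm1$.
For $a\in I$ denote by $x_{i,a}$ the image of $x_i$ in the Pontryagin ring $H_*(T(I))$ under $\{a\}\subset I$, and assign it weight $i$.

\begin{prop}\label{prop:basis}
The images under $\varepsilon$ of the monomials of weight at most $n$ in the $x_{i,a}$ form a basis of $H_*(\Phi_n(I))$.
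\end{prop}
\begin{proof}
Put $u_{1,a}=x_{1,a}-1$, and $u_{i,a}=x_{i,a}$ for $i\ge2$.
The monomials of weight at most $n$ in the $u_{i,a}$ and those in the $x_{i,a}$ are related by a unitriangular integer matrix.
So we may use the former.

We have $\langle s_0,x_1-1\rangle=1$.
By Lemma \ref{lemma:symbol} and naturality in $I$, each $\varepsilon(u_{i,a})$ has a lift to $W^i(I)$ with image $\pm y_{i,a}$ in $\gr^i(I)$.
By multiplicativity, a monomial of weight $m$ in the $u_{i,a}$ has a lift to $W^m(I)$ whose image in $\gr^m(I)$ is, up to sign, the same monomial in the $y_{i,a}$.
By \eqref{eq:grpoly} these images form a basis of the associated graded of $H_*(\Phi_n(I))$.
\end{proof}

\section{Chains on Hilbert schemes}\label{sect:main}
Let $\Surf$ be the category of complex surfaces and open holomorphic embeddings.
Let $\Disk\subset\Surf$ be the full subcategory of finite disjoint unions of balls, including the empty one.
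The slice category $\Disk_{/S}$ is equivalent to the poset of open subsets of $S$ that belong to $\Disk$.

\subsection{Reduction to unions of balls}
Given a functor $\Psi\colon\Fin\to\D(\Z)$, extend it to all sets by filtered colimits.
For a space $X$ let $\Psi[X]$ be the geometric realization of $\Psi(\Sing_\bullet X)$.
By \eqref{eq:gr} and the definition of the derived functor,
\begin{equation}\label{eq:grS}
\gr^n[X]\simeq\LL F^n(C_*(X)[-2])[2n].
\end{equation}

\begin{lemma}\label{lemma:descent}
For $S\in\Surf$ there are natural equivalences
$$\colim_{U\in\Disk_{/S}}C_*(U^{[n]})\simeq C_*(S^{[n]}),\qquad \colim_{U\in\Disk_{/S}}\Psi(\pi_0U)\simeq\Psi[S].$$
\end{lemma}
\begin{proof}
We use the following theorem \cite[A.3.1]{Lurie}.
Let $\chi$ be a functor from a small category to the open subsets of a space $X$.
Suppose that for each $x\in X$ the full subcategory of objects $U$ with $x\in\chi(U)$ is weakly contractible.
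Then $X$ is weakly equivalent to the homotopy colimit of $\chi$.

For a finite subset of $S$, the poset of those $U\in\Disk_{/S}$ that contain it is cofiltered, hence weakly contractible.
So the theorem applies to $\chi(U)=U^{[n]}\subset S^{[n]}$, which gives the first equivalence.
It also applies to $\chi(U)=U^k\subset S^k$.

For the second equivalence consider the natural maps
$$\colim_U\Psi(\pi_0U)\longleftarrow\colim_U\Psi[U]\longrightarrow\Psi[S].$$
All three terms commute with colimits and shifts in $\Psi$.
The functors $\Psi_k(I)=\Z^{I^k}$, $k\ge0$, generate all functors $\Fin\to\D(\Z)$ under these operations, and $\Psi_k[X]=C_*(X^k)$.
For $\Psi_k$ the left map is an equivalence because balls are contractible.
The right map is an equivalence by the previous paragraph.
\end{proof}

\subsection{The tautological map}
Let $\V\simeq\coprod_mBU(m)$ be the realization of the simplicial groupoid of complex vector bundles on $\Delta^\bullet$.
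Direct sums make $I\mapsto\V^I$ a functor on $\Fin$.
Group completion gives a natural additive map $\V^I\to T(I)$ \cite{Segal74}.

Let $U=\coprod_{a\in I}U_a$ be a union of balls.
On $\coprod_mU^{[m]}$ there is a family of vector bundles indexed by $a\in I$, with fibres $H^0(\mathcal O_{Z\cap U_a})$.
For an embedding $U\subset U'$ in $\Disk$ there are canonical isomorphisms
$$H^0(\mathcal O_{Z\cap U'_b})=\bigoplus_{U_a\subset U'_b}H^0(\mathcal O_{Z\cap U_a}),$$
compatible with composition of embeddings.
Pulling these bundles back to singular simplices gives a pseudonatural transformation of groupoid-valued functors on $\Disk\times\Delta^{op}$.
After realization we obtain a natural transformation of functors on $\Disk$:
\begin{equation}\label{eq:taut}
\coprod_mU^{[m]}\longrightarrow\V^{\pi_0U}\longrightarrow T(\pi_0U).
\end{equation}
Composing with $\varepsilon$ gives natural maps
$$\theta_n\colon\bigoplus_{m\le n}C_*(U^{[m]})\longrightarrow\Phi_n(\pi_0U).$$
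By construction, $\theta_n$ restricted to the summands $m<n$ and followed by $\Phi_n\to\Phi_{n-1}$ is $\theta_{n-1}$.

\begin{prop}\label{prop:key}
For every $U\in\Disk$ and $n\ge0$ the map $\theta_n$ is an equivalence.
\end{prop}
\begin{proof}
Let $I=\pi_0U$.
Let $x_i\in H_{2i-2}(T)$ be the image of $[M_i]$ under the map classifying $\mathcal O^{[i]}$.
By part 2 of Theorem \ref{thrm:plane}, Proposition \ref{prop:basis} applies to these classes.

Consider a monomial $\prod_jx_{i_j,a_j}$ of weight $m\le n$.
Choose pairwise disjoint balls $B_j\subset U_{a_j}$ and a coordinate chart on each.
They give an embedding $\prod_jM_{i_j}\subset U^{[m]}$.
The $a$-th tautological bundle restricts to the direct sum of the bundles $\mathcal O^{[i_j]}$ with $a_j=a$.
Hence \eqref{eq:taut} sends the fundamental class of $\prod_jM_{i_j}$ to the given monomial.
By Proposition \ref{prop:basis}, $\theta_n$ is surjective on homology.

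By part 1 of Theorem \ref{thrm:plane} and the K\"unneth theorem, $H_*(U^{[m]})$ is free.
Its rank is the coefficient of $z^m$ in $\prod_{i\ge1}(1-z^i)^{-|I|}$, which is the number of monomials of weight $m$.
So $H_*(\theta_n)$ is a surjection between free abelian groups of the same finite rank, hence an isomorphism.
\end{proof}

\begin{thrm}\label{thrm:main}
For every $n\ge0$ there is an equivalence of functors $\Surf\to\D(\Z)$:
$$C_*(S^{[n]})\simeq\LL F^n\big(C_*(S)[-2]\big)[2n].$$
In particular the groups $H_*(S^{[n]})$ depend only on the groups $H_*(S)$.
\end{thrm}
\begin{proof}
For $U\in\Disk$ consider the natural map
$$\gr^n(\pi_0U)\longrightarrow\Phi_n(\pi_0U)\xrightarrow{\ \theta_n^{-1}\ }\bigoplus_{m\le n}C_*(U^{[m]})\longrightarrow C_*(U^{[n]}).$$
Under $\theta_n$, the projection $\Phi_n\to\Phi_{n-1}$ restricts on the summands $m<n$ to $\theta_{n-1}$, which is an equivalence.
Its fibre $\gr^n$ therefore maps by an equivalence to the quotient by these summands, which is $C_*(U^{[n]})$.

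By Lemma \ref{lemma:descent}, the functors $S\mapsto C_*(S^{[n]})$ and $S\mapsto\gr^n[S]$ are the left Kan extensions from $\Disk$ of these two equivalent functors.
Now apply \eqref{eq:grS}.
The last assertion holds because a complex of free abelian groups is determined up to homotopy equivalence by its homology.
\end{proof}

The same argument shows that all cohomology classes of $S^{[n]}$ come from K-theory.
Compare the generators found by Markman for Poisson surfaces \cite{Markman}.

\begin{cor}
The maps \eqref{eq:taut} induce a map $S^{[n]}\to\Omega^\infty(\ku\wedge S_+)$ in the homotopy category that is split injective on integral chains.
In particular it is surjective on cohomology with any coefficients.
\end{cor}
\begin{proof}
The map is obtained by taking the homotopy colimit over $\Disk_{/S}$, using $T(\pi_0U)\simeq\Omega^\infty(\ku\wedge U_+)$.
Let $\Psi(I)=C_*(T(I))$.
Since $\Omega^\infty$ commutes with sifted colimits of connective spectra, $\Psi[S]\simeq C_*(\Omega^\infty(\ku\wedge S_+))$.
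The equivalence $\theta_n$ factors through $\Psi(\pi_0U)$, so the claim follows from Lemma \ref{lemma:descent}.
\end{proof}

\begin{rmrk}
There is a natural exact sequence $0\to L\to F^2(L)\to\Gamma^2(L)\to0$.
With d\'ecalage \cite[I.4.3.2.1]{Illusie}, the theorem gives a triangle
$C_*(S)[2]\to C_*(S^{[2]})\to C_*(\SP^2S)$.
Its terms are those predicted by the map $S^{[2]}\to\SP^2S$, which is a $\mathbb P^1$-bundle over the diagonal and an isomorphism elsewhere.
\end{rmrk}

\section{The derived functor on cyclic groups}\label{sect:cyclic}
Fix a prime $p$ and put $R=\Z_{(p)}$.
For a complex $E$ graded by weight, let $E\langle i\rangle$ be the same complex with all weights multiplied by $i$.
For $k\ge1$ let
$$D_k=R\oplus\bigoplus_{d\ge1}R/p^{\,k+v_p(d)},$$
in degree $0$, with $R$ in weight $0$ and the $d$-th summand in weight $d$.

\subsection{A Koszul complex}
We use the free $\delta$-ring on one generator \cite{Joyal}.
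This is $A=R[a_0,a_1,\dots]$, with $a_s$ of weight $p^s$ and with the lift of Frobenius $\phi(a_s)=a_s^p+pa_{s+1}$.
Put $\delta u=(\phi(u)-u^p)/p$.
Then $a_s=\delta^sa_0$, the maps $\delta$ and $\phi$ commute, and
\begin{equation}\label{eq:delta}
\delta(u+v)-\delta u-\delta v\in(uv),\qquad\delta(uv)=u^p\,\delta v+\phi(v)\,\delta u .
\end{equation}
Let $K_k$ be the Koszul complex of $A$ on the sequence $\delta^s(p^ka_0)$, $s\ge0$.
Clearly $K_0\simeq R$.

\begin{prop}\label{prop:koszul}
For $k\ge1$ there is an equivalence $K_k\simeq D_k\otimes K_{k-1}\langle p\rangle$. Consequently
$$K_k\simeq\bigotimes_{r=0}^{k-1}D_{k-r}\langle p^r\rangle .$$
\end{prop}
\begin{proof}
Put $f=p^ka_0$, $g=p^{k-1}a_0$ and $J_s=(f,\delta f,\dots,\delta^sf)$.

1. We have $\delta f=\phi(g)-p^{kp-1}a_0^p$.
Since $kp-1\ge k$, this gives $\phi(g)\equiv\delta f$ modulo $J_0$.
By \eqref{eq:delta} we have $\delta(J_s)\subset J_{s+1}$, and induction on $s$ gives
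$$\phi(\delta^sg)\equiv\delta^{s+1}f\pmod{J_s}.$$
So the sequences $(f,\delta f,\delta^2f,\dots)$ and $(f,\phi(g),\phi(\delta g),\dots)$ differ by a homogeneous unitriangular matrix, and their Koszul complexes are isomorphic.
Thus $K_k$ is the cone of multiplication by $f$ on $M=A\otimes_{\phi,A}K_{k-1}$.

2. For $d=\sum d_sp^s$ with $0\le d_s<p$, put $e_d=\prod a_s^{d_s}$. It has weight $d$.
The $e_d$ form a basis of $A$ over $\phi(A)$: this is clear modulo $p$, and each weight of $A$ is a free $R$-module of finite rank.
Hence
$$M=\bigoplus_{d\ge0}e_d\otimes K_{k-1}\langle p\rangle .$$
Let $d\ge1$ and $v=v_p(d)$.
Applying $a_s^p=\phi(a_s)-pa_{s+1}$ successively for $s=0,\dots,v-1$, we get
\begin{equation}\label{eq:mult}
a_0e_{d-1}=(-p)^ve_d+\sum_{s<v}(-p)^s\phi(a_s)\,e_{d-p^{s+1}} .
\end{equation}

3. The ideal $J=(g,\delta g,\delta^2g,\dots)$ is stable under $\phi$.
If $p^ju\in J$, then $p^{j+1}\delta u=\phi(p^ju)-p^ju^p\in J$.
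By induction $p^{k-1+s}a_s\in J$ for all $s$.
Multiplication by a homogeneous element of $J$ is null-homotopic on the Koszul complex $K_{k-1}$, by a homogeneous homotopy.

Multiply \eqref{eq:mult} by $p^k$.
The terms of the sum give matrix entries of $f$ that act on $K_{k-1}$ as $\pm p^{k+s}a_s$, so they are null-homotopic.
Thus $f\colon M\to M$ is homotopic to the map
$$e_{d-1}\otimes\xi\longmapsto\pm p^{\,k+v_p(d)}e_d\otimes\xi .$$
The cone of this map is $D_k\otimes K_{k-1}\langle p\rangle$.
\end{proof}

\subsection{Cyclic groups}
Recall the complex $E_q$ from the introduction.

\begin{prop}\label{prop:cyclic}
For $q=p^k$ with $k\ge1$, we have $\LL F(\Z/q)\simeq E_q$ and $\LL F(\Z/q[-1])\simeq E_q^\vee$.
\end{prop}
\begin{proof}
The Dold--Kan functor sends $\Z\xrightarrow{q}\Z$ to a two-sided bar construction.
Applying $F$ gives $\LL F(\Z/q)\simeq\Lambda\otimes^{L}_\Lambda\Z$, where $\Lambda$ acts on the left factor through $F(q)$.
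The map $F(q)$ is multiplication by $q$ on indecomposables, so it becomes an isomorphism after inverting $p$.
Hence in positive weights the homology consists of finite $p$-groups, and we may tensor with $R$.

Let $P_i\in\Lambda$ be the power sums.
The ring endomorphism $\phi$ of $\Lambda$ with $\phi(P_i)=P_{pi}$ raises the variables of a symmetric function to the $p$-th power, so it lifts Frobenius.
Modulo decomposables $P_i\equiv ih_i$, and therefore
$$\delta^s(P_d)\equiv p^{-s}P_{dp^s}\equiv d\,h_{dp^s}.$$
So the elements $\delta^s(P_d)$ with $p\nmid d$ and $s\ge0$ are polynomial generators of $\Lambda\otimes R$. That is,
$$\Lambda\otimes R=\bigotimes_{p\nmid d}A\langle d\rangle .$$
The map $F(q)$ sends $P_i$ to $qP_i$.
It commutes with $\phi$, hence with $\delta$, and so it sends $\delta^s(P_d)$ to $\delta^s(qP_d)$.
Resolving $R$ by the Koszul complex on these generators and using Proposition \ref{prop:koszul}, we find
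$$\LL F(\Z/q)\otimes R\simeq\bigotimes_{p\nmid d}K_k\langle d\rangle\simeq\bigotimes_{p\nmid d}\ \bigotimes_{r<k}D_{k-r}\langle dp^r\rangle .$$
The integers $i=dp^r$ that occur are exactly those not divisible by $q$, so this is $E_q\otimes R$.

The cochain complex $\Z\xrightarrow{q}\Z$ representing $\Z/q[-1]$ is dual to the chain complex representing $\Z/q$.
The second assertion thus follows from the self-duality of $F$.
\end{proof}

\section{Applications}\label{sect:apps}
In this section $S$ is a non-empty complex surface with finitely generated homology.
The notation $b_j$, $T_j$, $G$ is that of the introduction.

\subsection{G\"ottsche's formula over the integers}
\begin{thrm}\label{thrm:formula}
There is an equivalence of complexes graded by weight
$$\bigoplus_{n\ge0}C_*(S^{[n]})[-2n]\simeq G\otimes\bigotimes_{q\in T_1}E_q^\vee\otimes\bigotimes_{q\in T_2}E_q .$$
\end{thrm}
\begin{proof}
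Since $S$ is an oriented $4$-manifold, $H_0(S)$, $H_3(S)$ and $H_4(S)$ are torsion-free.
So $C_*(S)[-2]$ is equivalent to
$$\bigoplus_{j=0}^4\Z^{b_j}[j-2]\ \oplus\bigoplus_{q\in T_1}\Z/q[-1]\ \oplus\bigoplus_{q\in T_2}\Z/q .$$
The functor $\LL F$ takes this sum to a tensor product.
By Lemma \ref{lemma:move}, each factor can be computed either simplicially or cosimplicially.
The factors are given by Propositions \ref{prop:spheres} and \ref{prop:cyclic}.
Now apply Theorem \ref{thrm:main}.
\end{proof}

\begin{cor}
For every prime $p$,
$$\sum_{n,j}\dim H_{2n+j}(S^{[n]};\Fp)\,t^jz^n=G(t,z)
\prod_{\substack{q\in T_1\\ p\mid q}}\ \prod_{\substack{i\ge1\\ q\nmid i}}\frac{1+t^{-1}z^i}{1-z^i}
\ \prod_{\substack{q\in T_2\\ p\mid q}}\ \prod_{\substack{i\ge1\\ q\nmid i}}\frac{1+tz^i}{1-z^i}.$$
\end{cor}
\begin{proof}
If $p\mid q$, the mod $p$ Poincar\'e series of the $i$-th factor of $E_q$ is
$$1+(1+t)\frac{z^i}{1-z^i}=\frac{1+tz^i}{1-z^i}.$$
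Dualizing replaces $t$ by $t^{-1}$.
If $p\nmid q$, then $E_q\otimes\Fp\simeq\Fp$.
\end{proof}

Without the conditions $q\nmid i$, the right side would be G\"ottsche's product formed with the mod $p$ Betti numbers of $S$.
So that product gives the mod $p$ Betti numbers of $S^{[n]}$ exactly when $n$ is smaller than every power of $p$ occurring in $T_1\cup T_2$.

\subsection{Torsion and stability}
\begin{cor}
Let $n\ge1$.
If $H_*(S)$ has no $p$-torsion, then neither does $H_*(S^{[n]})$.
If the $p$-primary torsion of $H_*(S)$ has exponent $p^k>1$, then that of $H_*(S^{[n]})$ has exponent $p^{k+\lfloor\log_pn\rfloor}$.
\end{cor}
\begin{proof}
By Theorem \ref{thrm:formula}, $C_*(S^{[n]})\otimes\Z_{(p)}$ is a sum of shifted derived tensor products of cyclic $\Z_{(p)}$-modules.
Each finite factor has order $p^{k'-v_p(i)+v_p(d)}$, with $p^{k'}\in T_1\cup T_2$ and $di\le n$.
This gives the first statement and the upper bound in the second.
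The bound is attained by the summand with $k'=k$, $i=1$ and $d=p^{\lfloor\log_pn\rfloor}$, tensored with the part of $G$ of weight $n-d$.
That part is non-zero because $b_0\ge1$.
\end{proof}

For projective $S$ the first statement is Totaro's theorem \cite{Totaro20}.

\begin{cor}
Let $S$ be connected.
Then $H_j(S^{[n]})$ is isomorphic to a direct summand of $H_j(S^{[n+1]})$, and the two groups are isomorphic for $n\ge j$.
\end{cor}
\begin{proof}
In Theorem \ref{thrm:formula}, shift the part of weight $n$ back by $2n$.
One tensor factor of $G$ is then a polynomial ring on a class of weight $1$ and degree $0$.
Let $\bigoplus_wC_w$ be the tensor product of all the other factors, so that $C_*(S^{[n]})\simeq\bigoplus_{w\le n}C_w$.
The other generators of $G$ have weight $i$ and degree $2i-2+r$ with $(i,r)\ne(1,0)$, and this degree is at least $i$.
A cyclic summand of weight $w\ge1$ in a factor of $E_q$ or $E_q^\vee$ has degree at least $2w-1\ge w$.
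Hence $C_w$ has no homology below degree $w$.
\end{proof}

\subsection{Enriques surfaces}
For an Enriques surface, $(b_0,\dots,b_4)=(1,0,10,0,1)$ and $T_1=T_2=\{2\}$.
The torsion of $H_*(S^{[n]})$ is therefore $2$-primary, of exponent $2^{1+\lfloor\log_2n\rfloor}$.
The complex $E_2$ is $\Z/2$ in weight $1$ and $\Z/4$ in weight $2$.
For $n=2$, Theorem \ref{thrm:formula} gives:
$$\begin{array}{c|l@{\qquad}c|l}
j&H_j(S^{[2]})&j&H_j(S^{[2]})\\ \hline
0&\Z&5&\Z/2\\
1&\Z/2&6&\Z^{11}\oplus\Z/2\\
2&\Z^{11}\oplus\Z/2&7&0\\
3&(\Z/2)^{11}\oplus\Z/4&8&\Z\\
4&\Z^{66}\oplus(\Z/2)^{11}\oplus\Z/4&&
\end{array}$$

\end{document}
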